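\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\hat{\mathcal{O}}}
\newcommand{\eps}{\epsilon}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{subsubsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
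\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title[Local structure of $p$-adic Lie torsors]{A $p$-adic Lie torsor with irrational geometric Sen morphism is locally \'etale over the perfectoid torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local structure theorem for $p$-adic Lie torsors over smooth rigid analytic varieties of any dimension. Suppose the geometric Sen morphism is injective at a point, and that its image neither contains a rational line nor lies in a rational hyperplane. Then near that point the torsor is \'etale over the perfectoid torus, so its tilt is the perfection of a smooth rigid analytic variety. No de Rham hypothesis, integral model, or moduli interpretation is needed. In particular, after fixing the determinant, every local or global Shimura variety at infinite level has such charts at all non-special points.
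\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC-Sen} attach to a $p$-adic Lie torsor $\tilde{X}$ over a smooth rigid analytic variety a linear invariant, its geometric Sen morphism. For a de Rham torsor, Howe \cite{Howe-KS} identifies it with the unique lift of the Kodaira--Spencer morphism, and thereby with the derivative of a period map. This is part of a program to treat spaces like $\tilde{X}$ as manifolds, with tangent spaces built from the geometric Sen morphism (see \cite{Howe-Inscription} and \cite[\S1.3]{BCH}). One would like to know whether this infinitesimal structure can be integrated: does $\tilde{X}$ have charts?

We show that it does, at every point where the geometric Sen morphism is injective and in general position with respect to the $\Qp$-structure of the Lie algebra (Theorem~\ref{thm.main}). The charts are \'etale maps to the perfectoid torus. Near such a point, an infinite tower in characteristic zero is therefore described by one smooth variety of finite type in characteristic $p$. This is stronger than both perfectoidness (\S\ref{sss.perfectoidness}) and cohomological smoothness (\S\ref{sss.smoothness}), the two properties of these towers that have mainly been studied.

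\subsection{Statement of the main result}
Let $C/\Qp$ be complete and algebraically closed. We trivialize Tate twists by choosing $p$-power roots of unity. Let $X/C$ be a smooth rigid analytic variety of pure dimension $d$, let $K$ be a compact $p$-adic Lie group with Lie algebra $\mf{g}$, and let $\tilde{X}\to X$ be a pro-\'etale $K$-torsor.

\subsubsection{The geometric Sen morphism}
After pullback to $\tilde{X}$, the morphism of \cite[Theorem 1.0.4]{RC-Sen} takes the form
\[ \kappa: T_{X/C}\otimes_{\cO}\hO\longrightarrow \mf{g}\otimes_{\Qp}\hO. \]
For a point $x\in|\tilde{X}|$ of any rank, let $C_x$ be a completed algebraic closure of its residue field. We write $\kappa_x$ for the fiber of $\kappa$ and $\mf{a}_x\subseteq\mf{g}\otimes C_x$ for its image. We call $\kappa_x$ \emph{irrational} if $\mf{a}_x\cap\mf{g}=0$ and there is no proper $\Qp$-subspace $\mf{h}\subset\mf{g}$ with $\mf{a}_x\subseteq\mf{h}\otimes C_x$.

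\subsubsection{Charts}
Let $\T^d=\Spa C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$, and let $\T^d_\infty$ be the perfectoid torus obtained by adjoining all $p$-power roots of the $T_i$. A morphism is \emph{standard \'etale} if it is a composite of rational embeddings and finite \'etale maps. For a rigid analytic variety $Y$ over the tilt $C^\flat$, we write $Y^\perf$ for its completed perfection.

\begin{maintheorem}\label{thm.main}
Let $x\in|\tilde{X}|$ be a point at which $\kappa_x$ is injective.
\begin{enumerate}
\item Some open neighborhood of $x$ is an affinoid perfectoid object of $X_\proet$.
\item If $\mf{a}_x\cap\mf{g}=0$, then some open neighborhood of $x$ is a pro-finite \'etale cover of a space that is standard \'etale over $\T^d_\infty$.
\item If $\kappa_x$ is irrational, then some open neighborhood $V$ of $x$ is itself standard \'etale over $\T^d_\infty$, and $V^\flat\cong Y^\perf$ for a smooth affinoid variety $Y/C^\flat$.
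\end{enumerate}
\end{maintheorem}

The main assertion is (3). Part (1) is the first step of its proof.

\begin{remark}\label{rem.center}
Since $\kappa$ is a Higgs field, $\mf{a}_x$ is an abelian subalgebra. If it contains $v\in\mf{g}$, then it lies in the centralizer of $v$, which is a rational subspace. So when $\mf{g}$ has trivial center, $\kappa_x$ is irrational as soon as $\mf{a}_x$ lies in no rational hyperplane.
\end{remark}

\begin{remark}
The condition on hyperplanes cannot be dropped from (3) (Example~\ref{ex.modular}), though we do not prove a general converse. The condition $\mf{a}_x\cap\mf{g}=0$ is a limitation of the proof, as the torsor $\T^d_\infty\to\T^d$ shows. We do not claim that $Y$ is canonical or that an open subgroup of $K$ acts on it.
\end{remark}

\subsubsection{Sketch of proof}
Over a ball of radius about $|p|^n$, the layers of the tower near level $n$ agree with the isogeny tower of a $p$-divisible group, and the Hodge--Tate map of this group is $\kappa$ (Proposition~\ref{prop.linear}). These balls shrink as $n$ grows, while we need estimates over a fixed neighborhood. We obtain them from an averaging operator, of norm close to $1$ uniformly in $n$, which turns functions on the family of all small balls into functions at finite level (Proposition~\ref{prop.average}). It shows that each degree $p$ layer is integrally defined by one equation, up to a small error, and in case (3) that this equation is purely inseparable modulo a fixed $p^\delta$.

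We then lift these equations one at a time to purely inseparable equations over $\cO_{C^\flat}$. Each lift loses some precision. The finite levels turn out to be nearly smooth, uniformly in $n$, and this lets us regain the precision by Newton's method (Proposition~\ref{prop.tilt}).

Several ideas here have precedents. The comparison of ramification with the Lie filtration goes back to Sen \cite{Sen}, and measuring ramification by splitting over tubes is due to Abbes and Saito \cite{AS}. The averaging uses Tate's normalized traces \cite{Tate}. The $p$-divisible groups that serve as our local models are the basic examples of \cite{BCH}. The passage to characteristic $p$ is in the spirit of the field of norms \cite{Wintenberger, Scholl} and of Elkik's approximation method \cite{Elkik}. In contrast with the field of norms, our transition maps need not be congruent to a power of Frobenius.

\subsection{Examples and applications}

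\begin{example}[Shimura varieties]\label{ex.shimura}
Let $\mc{S}$ be either a connected component of a Shimura variety over $C$, with neat tame level and infinite level at $p$, or a fiber of the determinant map on an infinite level local Shimura variety over $C$. Write $G$ for the group. Locally, $\mc{S}$ is a torsor for a compact group with Lie algebra $\mf{g}=\Lie G^{\mathrm{der}}(\Qp)$. Let $\mf{p}_x\subseteq\mf{g}\otimes C_x$ be the stabilizer of the Hodge--Tate filtration at $x$. By \cite{RC-Shimura, DRC}, or by \cite{Howe-KS}, $\kappa_x$ is an isomorphism onto the nilpotent radical $\mf{n}_x$ of $\mf{p}_x$.

Call $x$ \emph{non-special} if $\mf{p}_x\cap\mf{g}=0$. Since $\mf{n}_x\subseteq\mf{p}_x=\mf{n}_x^\perp$ for the Killing form, $x$ is non-special exactly when $\kappa_x$ is irrational. Hence, for every group and every prime, \emph{$\mc{S}$ is \'etale over $\T^d_\infty$ in a neighborhood of each non-special point}.
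\end{example}

\begin{example}[The modular curve]\label{ex.modular}
Here part (2) applies when $\pi_\HT(x)\notin\mathbb{P}^1(\Qp)$. Part (3) applies when, in addition, $\pi_\HT(x)$ is not defined over a quadratic extension of $\Qp$. By Ivanov and Weinstein \cite{IW}, the latter set is exactly the cohomologically smooth locus. So in this case part (3) finds all of the points at which a chart exists.
\end{example}

\begin{example}[de Rham torsors]
Suppose $\tilde{X}/X$ comes from a de Rham torsor over a $p$-adic field, and that its Kodaira--Spencer morphism is injective at $x$. By the main theorem of \cite{Howe-KS}, $\kappa_x$ is injective and $\mf{a}_x\subseteq\mathrm{Fil}^1_\HT(\mf{g}\otimes C_x)$. Thus part (1) applies at $x$, and part (2) applies if $\mathrm{Fil}^1_\HT$ contains no non-zero rational vector. This includes the non-minuscule period domains of \cite{Howe-KS} whose period map is an immersion.
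\end{example}

\subsubsection{Perfectoidness}\label{sss.perfectoidness}
Part (1) is one implication of \cite[Conjecture 3.3.5]{RC-Sen}. The other implication was disproved by Qiu and Yu \cite{QY}. Bellovin, Cai, and Howe \cite{BCH} proved the conjecture for abelian varieties, and He \cite{He} proved a stalkwise form of (1) for algebraic towers over $p$-adic fields. Perfectoidness of Shimura varieties was proved in the Hodge type case by Scholze \cite{Scholze-Torsion}, in the pre-abelian case by Hansen and Johansson \cite{HJ}, and in general for large $p$ in \cite{Canonical} (see also \cite{Partofard}). Our argument is independent of these works, and it does not treat compactifications.

\subsubsection{Cohomological smoothness}\label{sss.smoothness}
The closest predecessor of part (3) is the theorem of Ivanov and Weinstein \cite{IW} that the non-special locus is cohomologically smooth for basic Rapoport--Zink spaces of EL type. Their proof uses the Jacobian criterion of Fargues and Scholze \cite{FS}, which applies to moduli of sections over the Fargues--Fontaine curve and does not produce charts. Since perfection does not change the associated diamond, part (3) and \cite[\S24]{Scholze-Diamonds} show that every $p$-adic Lie torsor is $\ell$-cohomologically smooth, for all $\ell\neq p$, near each point where $\kappa$ is injective and irrational.

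\subsection{Outline}
In \S\ref{s.towers} we give an algebraic criterion for a tower to tilt to the perfection of a smooth variety. In \S\ref{s.balls} we describe a Lie torsor over small balls and construct the averaging operators. In \S\ref{s.proof} we prove Theorem~\ref{thm.main}.

\section{Nearly monogenic towers}\label{s.towers}

\subsection{The criterion}
We normalize $|p|=1/p$ and write $\|\cdot\|$ for supremum norms. Fix $\varpi\in C^\flat$ with $\varpi^\sharp=p$, together with compatible rational powers $\varpi^a$, and write $p^a$ also for the element $(\varpi^a)^\sharp$ of $C$. For $0<a\le1$ we identify $\cO_C/p^a$ with $\cO_{C^\flat}/\varpi^a$. If $A$ is a reduced affinoid $C$-algebra, then $A^\circ$ is topologically of finite type and has an orthonormal basis over $\cO_C$ (\cite[\S6.4.3]{BGR} and \cite[\S2.3]{Bosch}).

\begin{definition}\label{def.tower}
Let $\delta,\eta>0$ be rational and let $e\ge1$ be an integer. Let $A_0\subset A_1\subset\cdots$ be smooth affinoid $C$-algebras of pure dimension $d$, each finite \'etale of degree $p$ over its predecessor, and put $R_j=A_j^\circ$. We call this a \emph{$(\delta,\eta,e)$-tower} if the following hold for every $j$.
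\begin{enumerate}
\item[(i)] There is a $z_j\in R_{j+1}$, with characteristic polynomial $P_j\in R_j[Z]$, such that $p^\eta R_{j+1}\subseteq R_j[z_j]\cong R_j[Z]/(P_j)$.
\item[(ii)] Either $P_j\equiv Z^p-f_j \bmod p^\delta$ for some $f_j\in R_j$ (a \emph{radicial step}), or the discriminant of $P_j$ divides $p^\eta$ (an \emph{\'etale step}).
\item[(iii)] Every element of $R_j$ is a $p$th power in $R_{j+e}/p^{1/2}$.
\end{enumerate}
\end{definition}

Let $R_\infty$ be the $p$-adic completion of $\bigcup R_j$. By (iii), $V=\Spa(R_\infty[1/p],R_\infty)$ is affinoid perfectoid.

\begin{proposition}\label{prop.tilt}
Consider a $(\delta,\eta,e)$-tower with $12p^e\eta\le\delta\le1/4$. Then there is a smooth affinoid variety $Y/C^\flat$ of pure dimension $d$ such that $V^\flat$ is a pro-finite \'etale cover of $Y^\perf$. If every step is radicial, then $V^\flat\cong Y^\perf$.
\end{proposition}

For the rest of this section we fix such a tower and put $\eta'=4p^e\eta$, so that $2\eta+\eta'\le\delta/2$. A bar denotes reduction modulo $p^{1/2}$.

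\subsection{Near smoothness}
Let $R=R_j$ and let $M$ be an $\bar{R}$-module. By a \emph{cocycle} we mean a symmetric $\cO_C$-bilinear map $c:\bar{R}\times\bar{R}\to M$ with
\[ x\,c(y,z)-c(xy,z)+c(x,yz)-z\,c(x,y)=0. \]
The \emph{coboundary} of a linear map $u:\bar{R}\to M$ is $\partial u(x,y)=xu(y)+yu(x)-u(xy)$. Because $\bar{R}$ is free over $\bar{\cO}_C$, cocycles modulo coboundaries classify the square-zero extensions of the commutative $\bar{\cO}_C$-algebra $\bar{R}$ by $M$.

\begin{lemma}\label{lem.smooth}
For every $j$, every $\bar{R}_j$-module $M$, and every cocycle $c$ with values in $M$, the cocycle $p^{\eta'}c$ is a coboundary.
\end{lemma}
\begin{proof}
Put $R=R_j$ and $R'=R_{j+e}$. Set $Q_0=R$ and $a_0=0$, and define inductively
\[ Q_{i+1}=Q_i[p^{a_i}z_{j+i}],\qquad a_{i+1}=pa_i+\eta. \]
By induction and (i), $p^{a_i}R_{j+i}\subseteq Q_i$, and $Q_{i+1}$ is the quotient of $Q_i[Z]$ by a monic polynomial. Put $Q=Q_e$ and $\pi=p^{\eta'/4}$. Then $\pi R'\subseteq Q\subseteq R'$, and $Q$ is free over $R$ with a basis containing $1$.

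Let $E$ be the extension of $\bar{R}$ defined by $c$. Lifting the monic polynomials one after another gives a free $E$-algebra which is an extension of $\bar{Q}$ by $M\otimes_R Q$. Push it out to $M'=M\otimes_RR'$. We obtain a cocycle $c''$ on $\bar{Q}$ with values in $M'$ whose restriction to $\bar{R}$ is cohomologous to the image of $c$. For $x,y\in\bar{R}'$, put
\[ c'(x,y)=\pi\, c''(\pi x,\pi y). \]
The cocycle identity for $c'$ at $(x,y,z)$ is the identity for $c''$ at $(\pi x,\pi y,\pi z)$. So $c'$ defines an extension $E'$ of $\bar{R}'$ by $M'$, and its class restricts on $\bar{R}$ to the image of $\pi^3c$.

Lifting to $E'$ and raising to the $p$th power is a well-defined ring map $\bar{R}'\to E'$, and it kills $p^{1/2p}$. Since the norm on $R'$ is power-multiplicative, Frobenius identifies $R'/p^{1/2p}$ with the subring of $p$th powers in $\bar{R}'$. Thus $E'$ splits over that subring. The splitting is $\cO_C$-linear because every scalar is a $p$th power. By (iii) the subring contains $\bar{R}$, so $\pi^3c$ becomes a coboundary in $M'$.

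Finally, multiplication by $\pi$ followed by the coefficient of $1$ is an $R$-linear map $R'\to Q\to R$. The induced map $M'\to M$ restricts to $\pi$ on $M$. Hence $\pi^4c$ is a coboundary.
\end{proof}

\subsection{Lifting to characteristic \texorpdfstring{$p$}{p}}
A \emph{lift} of $R_j$ is a flat, $\varpi$-adically complete $\cO_{C^\flat}$-algebra $B$ with an isomorphism of $\cO_C/p^\delta$-algebras $R_j/p^\delta\cong B/\varpi^\delta$. The isomorphism shows that $B$ is topologically of finite type and is the unit ball of a power-multiplicative norm. So $B[1/\varpi]$ is a reduced affinoid algebra of pure dimension $d$, and $B$ is its ring of power-bounded elements.

\begin{lemma}\label{lem.first}
The ring $R_0$ has a lift $B_0$, and $B_0[1/\varpi]$ is smooth over $C^\flat$.
\end{lemma}
\begin{proof}
Let $F$ be a topologically free $\cO_{C^\flat}$-module lifting $\bar{R}_0$. Lift the multiplication to a symmetric bilinear map $\mu:F\times F\to F$. Lift the inclusion $\bar{R}_0\subseteq\bar{R}_\infty$ to a linear map $\phi:F\to R_\infty^\flat$, which is necessarily an isometry. Then, with $\gamma=1/2$,
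\[ \phi(x)\phi(y)-\phi(\mu(x,y))=\varpi^\gamma c(x,y) \]
for a symmetric bilinear map $c$ with values in $R^\flat_\infty$. We show how to improve any such equation with $\gamma\ge1/2$, without changing $(\phi,\mu)$ modulo $\varpi^\delta$.

Associativity in $R^\flat_\infty$ shows that
\[ \varpi^\gamma\bigl(\phi(x)c(y,z)-c(\mu(x,y),z)+c(x,\mu(y,z))-\phi(z)c(x,y)\bigr)\in\phi(F). \]
As $\phi$ is an isometry, the factor $\varpi^\gamma$ may be removed. So $c$ induces a cocycle with values in $(R_\infty/R_0)/p^\delta$. By Lemma~\ref{lem.smooth} there are a linear map $u:F\to R^\flat_\infty$ and a symmetric bilinear map $\mu_1:F\times F\to F$ with
\[ \varpi^{\eta'}c\equiv\partial u+\phi\circ\mu_1 \pmod{\varpi^\delta}. \]
Replace $\phi$ by $\phi-\varpi^{\gamma-\eta'}u$ and $\mu$ by $\mu+\varpi^{\gamma-\eta'}\mu_1$. Since $\gamma-\eta'\ge\delta$, this replaces $\gamma$ by $\gamma+\delta-\eta'$. The process converges. In the limit, $B_0=\phi(F)$ is closed under multiplication and reduces to $R_0/p^\delta$. It contains an element congruent to $1$, and multiplication by this element is bijective on $B_0$, so $1\in B_0$. Thus $B_0$ is a lift.

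Write $B_0[1/\varpi]=\mc{T}/J$ for a Tate algebra $\mc{T}$. A bounded linear section of $\mc{T}/J^2\to\mc{T}/J$ gives a cocycle $c$ on $B_0$ with values in some bounded open $B_0$-submodule $M\subseteq J/J^2$. Lemma~\ref{lem.smooth}, applied to $M/\varpi^\delta$, gives
\[ c=\varpi^{-\eta'}\partial u+\varpi^{\delta-\eta'}c_1, \]
where $u$ and the cocycle $c_1$ take values in $M$. By iteration, $c$ is the coboundary of a bounded linear map. So $\mc{T}/J^2\to\mc{T}/J$ has an algebra section, the conormal sequence is split exact, and $\mc{T}/J$ is smooth.
\end{proof}

\begin{lemma}\label{lem.next}
Let $B_j$ be a lift of $R_j$, and let $\tilde{P}\in B_j[Z]$ be a monic polynomial of degree $p$ that reduces to $P_j \bmod p^\delta$. Then the ring $B_{j+1}$ of power-bounded elements in $B_j[1/\varpi][Z]/(\tilde{P})$ can be made into a lift of $R_{j+1}$, in such a way that $B_j\to B_{j+1}$ and $R_j\to R_{j+1}$ agree modulo $p^{\delta/2}$.
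\end{lemma}
\begin{proof}
Put $Q=R_j[z_j]$ and $\tilde{Q}=B_j[Z]/(\tilde{P})$, so that $Q/p^\delta=\tilde{Q}/\varpi^\delta$. The ideal $I=p^\eta R_{j+1}$ of $Q$ contains $p^\eta$, so it corresponds to an ideal $\tilde{I}$ of $\tilde{Q}$. We have $I^2\subseteq p^\eta I$ and $p^\delta\in p^\eta I$, and therefore $\tilde{I}^2\subseteq\varpi^\eta\tilde{I}$. Thus $B=\varpi^{-\eta}\tilde{I}$ is a flat and complete $\tilde{Q}$-algebra. The identification $I/p^\delta Q=\tilde{I}/\varpi^\delta\tilde{Q}$ induces a linear isomorphism $R_{j+1}/p^{\delta-\eta}\cong B/\varpi^{\delta-\eta}$. It extends the given map on $R_j$, and it is multiplicative modulo $p^\gamma$, where $\gamma=\delta-2\eta$.

Lift it to a linear map $\phi:\bar{R}_{j+1}\to B/\varpi^{1/2}$, and write $\phi(x)\phi(y)-\phi(xy)=\varpi^\gamma c(x,y)$. Then $c$ defines a cocycle with values in the $\bar{R}_{j+1}$-module $B/\varpi^{2\eta+\eta'}$. By Lemma~\ref{lem.smooth}, $\varpi^{\eta'}c=\partial u$ in this module. Since $\gamma-\eta'\ge\delta/2$, the map $\phi-\varpi^{\gamma-\eta'}u$ is multiplicative modulo $\varpi^\delta$. It sends $1$ to an invertible idempotent, hence to $1$. We obtain a map of flat $\cO_C/p^\delta$-algebras $R_{j+1}/p^\delta\to B/\varpi^\delta$ that agrees with $\phi$ modulo $p^{\delta/2}$, and so is an isomorphism. Thus $B$ is a lift, and in particular $B=B_{j+1}$.
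\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.tilt}]
Use Lemmas~\ref{lem.first} and~\ref{lem.next} to construct lifts $B_0\subset B_1\subset\cdots$. At a radicial step, choose $\tilde{P}$ of the form $Z^p-\tilde{f}$. At an \'etale step, choose any $\tilde{P}$; its discriminant divides $\varpi^\eta$. Let $Y_j=\Spa(B_j[1/\varpi],B_j)$. Then $Y_{j+1}^\perf\to Y_j^\perf$ is an isomorphism at a radicial step and a finite \'etale cover at an \'etale step.

Let $B_\infty$ be the completion of $\bigcup B_j$. We have $B_\infty/\varpi^{\delta/2}\cong R_\infty/p^{\delta/2}$. Frobenius is surjective on this quotient, hence on $B_\infty$, and $B_\infty$ is reduced. So $B_\infty$ is perfect, and
\[ B_\infty=\varprojlim_{x\mapsto x^p}B_\infty/\varpi^{\delta/2}\cong\varprojlim_{x\mapsto x^p}R_\infty/p^{\delta/2}=R_\infty^\flat. \]
Being perfect, $B_\infty$ is also the completed union of the perfections of the $B_j$. Hence $V^\flat=\varprojlim Y_j^\perf$, and we take $Y=Y_0$.
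\end{proof}

\section{Lie torsors over small balls}\label{s.balls}

\subsection{Coordinates}\label{ss.coordinates}
Theorem~\ref{thm.main} is local on $\tilde{X}$. We may therefore replace $K$ by an open subgroup and $X$ by an affinoid open $U$ of the corresponding quotient of $\tilde{X}$. Write $\tilde{U}\to U$ for the torsor.

By Ado's theorem, embed $\mf{g}$ in $M_r(\Qp)$. Put $\mf{k}=\mf{g}\cap M_r(\Zp)$, fix a basis $\mf{k}\cong\Zp^h$, and put $K_n=\exp(p^n\mf{k})$. We may assume that $K=K_a$ for some $a\ge5$. For $m<n$, the map $p^{-n}\log$ is a group isomorphism $K_n/K_{n+m}\cong\mf{k}/p^m$. Let $U_n=\tilde{U}/K_n$.

We may also assume there is a standard \'etale map $T:U\to\T^d$. Let $\B$ be the closed unit polydisc of dimension $d$, viewed as a group. For large $b$, the action of $t\in p^b\B$ on $\T^d$ by multiplication by $\exp(t)$ lifts uniquely to $U$, because the identity lift on $U\times\{0\}$ extends to a neighborhood. We write the action as $y\mapsto y+t$. The same holds for any one $U_n$, or any rational subset of it, with $b$ depending on that space.

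We will use the following \emph{spreading principle}. Let $Z$ be $U_n$ or $\tilde{U}$. A geometric point of $Z$ is the limit of its \'etale neighborhoods. So, given two finite \'etale covers of $Z\times\B$, a morphism between their restrictions to a geometric fiber extends over an \'etale neighborhood in $Z$ \cite[Proposition 11.23]{Scholze-Diamonds}. Since $\B$ is connected, a morphism is determined by its restriction to $Z\times\{0\}$. In particular, a morphism over $Z\times\{0\}$ that extends over each geometric fiber extends over $Z\times\B$.

\subsection{Linearization}
Let $L$ be an $h\times d$ matrix with entries in $p^2\hO^+(\tilde{U})$. Define
\[ \mc{E}_m=\{(y,t,u)\in\tilde{U}\times\B\times\T^h \;:\; u^{p^m}=\exp(L(y)t)\}. \]
This is a $\mf{k}/p^m$-torsor over $\tilde{U}\times\B$, trivialized along $t=0$ by $u=1$.

\begin{proposition}\label{prop.linear}
There is an integer $b$ such that the action of $p^{n+b}\B$ lifts to $U_n$ for all $n\ge a$. Write
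\[ \phi_n:\tilde{U}\times\B\to U_n,\qquad (y,t)\mapsto y+p^{n+b}t. \]
There is a matrix $L$ as above such that, for each $m$ and all sufficiently large $n$, we have $\phi_n^*U_{n+m}\cong\mc{E}_m$ as torsors trivialized along $t=0$. Moreover, $L$ is the matrix of $\pm p^b\kappa$ with respect to the vector fields $T_i\,\partial/\partial T_i$.
\end{proposition}
\begin{proof}
\emph{Step 1: lifting the action.} Let $H(n)$ be the statement that the action of $p^{n+b}\B$ lifts to $U_n$. Choose $b$ so that $H(n)$ holds for $a\le n\le a+3$.

Assume $H(n)$, and let $y$ be a geometric point of $\tilde{U}$ with values in $C'$. Line bundles on $\B_{C'}$ are trivial. So the fiber of $\phi_n^*U_{2n-1}$ at $y$ is the torsor of $p^{n-1}$th roots of an $h$-tuple $u$ of units on $\B_{C'}$ with $u(0)=1$. These units have integral coefficients. Let $\ell$ be the linear part of $u$. For $3\le k<n$,
\[ \log u(p^kt)=p^k\bigl(\ell(t)+p^{k-1}\rho_k(t)\bigr),\qquad \|\rho_k\|\le1,\quad\rho_k(0)=0. \]
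The ball $y+p^{n+k+b}\B$ lifts to $U_{n+k}$ if and only if $u(p^kt)$ has a $p^k$th root on $\B_{C'}$. This means that the series $\exp(\ell+p^{k-1}\rho_k)$ converges on $\B_{C'}$. Since $\exp(p^{k-1}\rho_k)$ is a unit there, the condition is equivalent to $\|\ell\|<|p|^{1/(p-1)}$, which does not depend on $k$. By the spreading principle, $H(n)$ and $H(n+3)$ imply $H(n+4)$. So $H(n)$ holds for all $n\ge a$.

\emph{Step 2: the matrix $L$.} Keep this notation. If $k+m<n$, the fiber at $y$ of $\phi_{n+k}^*U_{n+k+m}$ is the torsor of $p^m$th roots of $\exp(\ell+p^{k-1}\rho_k)$. If also $k\ge m+3$, this is the torsor of $p^m$th roots of $\exp(\ell)$. Apply this with $k=m+3$ and $k=m+4$. We find that, for $n$ beyond a bound depending only on $m$, the fiber of $\phi_n^*U_{n+m}$ at $y$ is independent of $n$ and is the torsor of $p^m$th roots of the exponential of a linear map.

Two linear maps give isomorphic torsors exactly when their difference has norm less than $|p|^{m+1/(p-1)}$. We may thus approximate the linear map at $y$ by one defined on an \'etale neighborhood of $y$, and spread out the isomorphism of torsors. These local choices define a matrix over $\cO^+/p^m$ on $\tilde{U}$, compatibly with $m$. Let $L$ be the limit. Then $\phi_n^*U_{n+m}\cong\mc{E}_m$ on each geometric fiber, hence globally. Replacing $b$ by $b+2$ multiplies $L$ by $p^2$.

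\emph{Step 3: comparison with $\kappa$.} Fix $y$ of rank one, a vector $v\in\cO_{C'}^d$, an integer $m$, and $n$ much larger than $m$. Pull $\tilde{U}\to U_n$ back to the circle $\T^1_{C'}=\Spa(R,R^+)$ along $\tau\mapsto\phi_n(y,(\tau-1)v)$. We obtain a $\Zp$-local system $\mathbb{L}$ of rank $r$ with monodromy
\[ \rho\equiv1+p^n\chi \pmod{p^{n+m}}, \]
where $\chi$ is the Kummer cocycle of $\exp((\tau-1)L(y)v)$.

We recall how the Sen operator is computed. On $\T^1_\infty$, sections of $\mathbb{L}\otimes\cO^+/p^n$ almost lift to $\mathbb{L}\otimes\hO^+$. So $\mathbb{L}\otimes\hO^+$ has a basis there that is congruent modulo $p^{n-1}$ to the constant basis. Let $\gamma$ generate the deck group. The operator $\gamma-1$ has an inverse of norm at most $p$ on the closed span of the non-integral powers of $\tau$. By successive approximation, we can change the basis by a matrix congruent to $1$ modulo $p^{n-2}$ so that $\gamma$ acts by some $W\in1+p^{n-1}M_r(R^+)$. In this basis $\kappa(\tau\,\partial/\partial\tau)=\pm\log W$, with a sign that depends only on conventions \cite{RC-Sen}.

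Let $\chi_0$ be the Kummer cocycle of $\tau$. The cocycles $\rho$ and $W^{\chi_0}$ differ by the coboundary of a matrix in $1+p^{n-2}M_r(\hO^+)$. Linearize this relation modulo $p^{n+m}$ and divide by $p^{n-2}$. This gives
\[ p^2[\chi]=p^{2-n}\log W\cdot[\chi_0]\quad\text{in } H^1(\T^1_{C'},M_r(\cO^+/p^{m+2})). \]
The group $H^1(\T^1_{C'},\hO^+)$ is almost computed on $\T^1_\infty$. Projecting to the integral powers of $\tau$ therefore gives an almost map from it to $R^+$, and likewise modulo powers of $p$. By \cite[Lemma 3.24]{Scholze-Survey}, this map sends the Kummer class of a unit $f$ to $\tau f'/f$. Applying it and evaluating at $\tau=1$, we get $L(y)v\equiv p^{-n}\log W(1)$ modulo $p^{m-1}$. The tangent vector $\tau\,\partial/\partial\tau$ at $1$ maps to $p^{n+b}v$. Hence $L(y)v\equiv\pm p^b\kappa_y(v)$ modulo $p^{m-1}$, and we let $m$ tend to infinity.
\end{proof}

\subsubsection{Shrinking}\label{sss.shrinking}
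To \emph{shrink} $\tilde{U}$ means to replace it by the preimage of a rational subset of some $U_{n_0}$ containing the image of $x$. For large $n$ this subset is stable under $p^{n+b}\B$. So, for large $n$, the new maps $\phi_n$ are base changes of the old ones.

From now on we assume that $\kappa_x$ is injective. After shrinking and reordering the basis of $\mf{k}$, the first $d$ rows of $L$ form a matrix $L'\in\mathrm{GL}_d(\hO(\tilde{U}))$.

\subsection{Averaging}
Let $\eps>0$ be rational. We call a morphism $\pi:W\to Z$ of diamonds over $C$ \emph{$\eps$-split} if there is an $\hO_Z$-linear map of $v$-sheaves
\[ E:\pi_*\hO_W\to\hO_Z\qquad\text{with}\qquad E(1)=1,\quad p^\eps E(\pi_*\hO_W^+)\subseteq\hO^+_Z. \]
This property is stable under base change. After base change to a Galois cover of $Z$, the map $E$ commutes with the deck group. The constants add under composition, and if a composite $W'\to W\to Z$ is $\eps$-split, then so is $W\to Z$. Recall that $\hO(Z)=\cO(Z)$ when $Z$ is a smooth rigid analytic variety.

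A finite \'etale cover carrying a function $\theta$ with $\tr\theta=1$ and $\|\theta\|<p^\eps$ is $\eps$-split, by $f\mapsto\tr(\theta f)$. By almost purity \cite[Theorem 7.9]{Scholze-Perfectoid}, a finite \'etale cover of an affinoid perfectoid space has such a function for every $\eps$. Taking a summable sequence of constants, we see that a countable tower of such covers is also $\eps$-split for every $\eps$.

Let $U_{n,N}=U_n[T^{1/p^N}]$ for $N\le\infty$, and let $S=\varprojlim_nU_{n,\infty}$. The spaces $U_{n,\infty}$ and $S$ are affinoid perfectoid.

\begin{proposition}\label{prop.average}
For every $\eps>0$ there is an $m$ such that, for all sufficiently large $n$, the map
\[ \mc{E}_m\times_{\tilde{U}}S\longrightarrow U_{n+m} \]
induced by $\phi_n$ is $\eps$-split. The conclusion persists if we increase $m$ or shrink $\tilde{U}$.
\end{proposition}
\begin{proof}
The last assertion follows by base change. Let $0<\lambda<1$ be a small rational number. We write $O(\lambda)$ for quantities bounded by a multiple of $\lambda$ that depends only on $d$. It suffices to find $m$ for which the map is $O(\lambda)$-split.

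\emph{Step 1: averaging in the toric tower.} Let $D\subset\T^d$ be the subgroup defined by $|q_i-1|\le|p|^\lambda$. Let $D_k$ be its preimage under the $p^k$th power map, with coordinates $v_i=q_i^{1/p^k}$. Then $\tilde{D}=\varprojlim D_k$ is an extension of $D$ by $\Gamma=\Zp^d$. The ring $\cO^+(D_k)$ is free over $\cO^+(D)$ on the monomials in the $(v_i-1)/p^{\lambda/p^k}$ with exponents less than $p^k$. So $p^{d\lambda}\cO^+(D_k)\subseteq\cO^+(D)[v_1,\dots,v_d]$, and the normalized trace $\cO(D_k)\to\cO(D)$ has norm at most $p^{d\lambda}$. Evaluating at $q=1$ gives a $\Gamma$-invariant functional on $\cO(\tilde{D})$, of norm at most $p^{d\lambda}$, that sends $1$ to $1$. Hence, for any $\Gamma$-torsor $P\to Z$, the associated bundle $(P\times\tilde{D})/\Gamma\to Z$ is $O(\lambda)$-split.

Choose $c$ such that $q^{p^c}\equiv1 \bmod p^2$ on $D$, and put $N=n+b+c$. The group $D$ acts on $U_n$ through the map $D\to\B$, $q\mapsto p^c\log q$, followed by $t\mapsto p^{n+b}t$. This action multiplies $T$ by $q^{p^N}$. It therefore lifts to an action on $U_{n,N}$ that multiplies $T^{1/p^N}$ by $q$. In the same way $\tilde{D}$ acts on $P=U_{n,\infty}$, extending the action of the deck group $\Gamma$ of $P\to U_{n,N}$. The automorphism $(y,q)\mapsto(yq,q)$ of $P\times\tilde{D}$ identifies the action map $P\times D\to U_{n,N}$ with the associated bundle. As $S\to P$ is $\lambda$-split, the action map
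\[ \alpha:S\times D\to U_{n,N} \]
is $O(\lambda)$-split. By Proposition~\ref{prop.linear}, for fixed $m,k$ and large $n$,
\[ \alpha^*U_{n+m,N+k}=W_{m,k}:=\mc{E}_m\times_{\tilde{U}\times\B}(S\times D_k). \]
The space $W_{m,k}$ does not depend on $n$.

\emph{Step 2: functions on $W_{m,k}$.} The logarithm is finite \'etale from $D$ onto a polydisc, and $L'$ is invertible. So the map
\[ S\times D\to S\times\T^d,\qquad(y,q)\mapsto\bigl(y,\exp(L'(y)p^c\log q)\bigr) \]
is standard \'etale. The tower $(W_{m,0})_m$ is pro-finite \'etale over the pullback of $S\times\T^d_\infty$ along this map. Thus $\varprojlim_mW_{m,k}$ and $\varprojlim_{m,k}W_{m,k}$ are affinoid perfectoid, and functions from finite level are dense in their rings (as in \cite[Lemmas 4.5 and 4.6]{Scholze-Hodge}).

In particular, $H^1(\Gamma,\cO^+(\varprojlim_{m,k}W_{m,k})/p)$ is almost zero. Apply this to the coordinate characters $\gamma\mapsto\gamma_i$. We obtain $m$, $k$, and functions $w_1,\dots,w_d$ on $W_{m,k}$ with
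\[ \|w_i\|\le p^\lambda,\qquad\|\gamma w_i-w_i-\gamma_i\|\le p^{\lambda-1}\quad\text{for all }\gamma\in\Gamma. \]
By almost purity, after increasing $m$ there is also a function $w_0$ on $W_{m,k}$ with $\|w_0\|\le p^\lambda$ whose trace to $W_{m,0}$ is $1$.

\emph{Step 3: descent to $U_{n+m}$.} Let $n$ be large and put $R=\cO^+(U_{n+m,N+k})$. Now let $\mathbb{Z}^d$ act on $R$ through the full deck group $(\mathbb{Z}/p^{N+k})^d$ over $U_{n+m}$. Apply the splitting of $\alpha$ to the $w_i$ and multiply by a suitable scalar $\pi=p^{O(\lambda)}$. This gives $z_0,\dots,z_d\in R$ such that the trace of $z_0$ to $U_{n+m,N}$ is $\pi$ and
\[ (p^N\gamma)\cdot z_i\equiv z_i+\pi\gamma_i \pmod{p^{1/2}}\qquad(\gamma\in\mathbb{Z}^d,\ 1\le i\le d). \]

Give $\mathbb{R}^d$ its standard translation-invariant ordered triangulation with vertex set $\mathbb{Z}^d$. For $1\le i\le d$, regard $\gamma\mapsto\gamma\cdot z_i$ as a $0$-cochain with values in $R/p^{1/2}$. Its coboundary $\omega_i$ takes values fixed by $p^N\mathbb{Z}^d$. So $\omega_i$ descends to a cocycle with constant coefficients on the real torus $\mathbb{R}^d/p^N\mathbb{Z}^d$, whose class is $\pi$ times the $i$th standard generator of $H^1$. Let $\theta$ be the value of $\omega_1\cup\dots\cup\omega_d$ on the unit cube. It is fixed by $p^N\mathbb{Z}^d$, and evaluation on the fundamental class gives
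\[ \sum_{\gamma\in(\mathbb{Z}/p^N)^d}\gamma\cdot\theta=\pi^d. \]
If $\tilde{\theta}\in R$ lifts $\theta$, the trace of $z_0\tilde{\theta}$ to $U_{n+m}$ is thus congruent to $\pi^{d+1}$ modulo $p^{1/2}$. For small $\lambda$ it is $\pi^{d+1}$ times a unit of $\cO^+(U_{n+m})$. Dividing by it gives a function of trace $1$ and norm at most $p^{O(\lambda)}$. So $U_{n+m,N+k}\to U_{n+m}$ is $O(\lambda)$-split, with a constant independent of $N$. The composite $W_{m,k}\to U_{n+m}$ is then $O(\lambda)$-split, and it factors through $\mc{E}_m\times_{\tilde{U}}S$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{s.proof}
We keep the notation of \S\ref{s.balls}, and verify the conditions of Definition~\ref{def.tower}.

\subsection{Perfectoidness}

\begin{lemma}\label{lem.frobenius}
There is an $m_0$ such that, for all large $n$, every element of $\cO^+(U_{n-1})$ is a $p$th power in $\cO^+(U_{n+m_0})/p^{1/2}$. The same $m_0$ works after any shrinking of $\tilde{U}$.
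\end{lemma}
\begin{proof}
Take $m_0$ and $E$ from Proposition~\ref{prop.average} with $\eps=1/2p$, and put $W=\mc{E}_{m_0}\times_{\tilde{U}}S$. Let $f\in\cO^+(U_{n-1})$. The function $f(y+p^{n-1+b}t)$ is a power series in $t$ with integral coefficients, so $f(y+p^{n+b}t)\equiv f(y) \bmod p$. Choose $g\in\cO^+(S)$ with $g^p\equiv f \bmod p$, and view $g$ as a function on $W$ through the projection to $S$. Then $g^p$ is congruent modulo $p$ to the pullback of $f$ along $W\to U_{n+m_0}$.

On an affinoid perfectoid cover $Z\to U_{n+m_0}$, choose $g'\in\cO^+(Z)$ with $g'^p\equiv f \bmod p$. Then $g\equiv g' \bmod p^{1/p}$ on $W\times_{U_{n+m_0}}Z$. Since $E(g')=g'$, we get $E(g)\equiv g' \bmod p^{1/2p}$. Therefore $E(g)$ lies in $\cO^+(U_{n+m_0})$ and satisfies $E(g)^p\equiv f \bmod p^{1/2}$.
\end{proof}

It follows that the completion of $\bigcup\cO(U_n)$ for the supremum norm is perfectoid. This proves part (1) of Theorem~\ref{thm.main}. From now on we assume $\mf{a}_x\cap\mf{g}=0$.

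\subsection{The layers of degree \texorpdfstring{$p$}{p}}
Multiplying the basis vectors of $\mf{k}$ by $p$, one at a time in cyclic order, gives lattices $\mf{k}=\mf{k}_0\supset\mf{k}_1\supset\cdots$ of successive index $p$, with $\mf{k}_{j+h}=p\mf{k}_j$. For large $j$ put $U^{(j)}=\tilde{U}/\exp(\mf{k}_j)$, so that $U^{(nh)}=U_n$. Refine the tower $(\mc{E}_m)$ in the same way to a tower $(\mc{E}^{(j)})_{j\ge0}$. For fixed $j$ and large $n$ we have $\phi_n^*U^{(nh+j)}=\mc{E}^{(j)}$.

\subsubsection{The $p$-divisible groups at $x$}
Let $\hat{\mathbb{G}}_m$ be the open unit disc around $1$, and consider the rigid analytic groups over $C_x$
\[ G_j=\{u\in\mf{k}_j\otimes_{\Zp}\hat{\mathbb{G}}_m \;:\; \log u\in\mf{a}_x\}. \]
By the classification of Fargues \cite{Fargues} and Scholze--Weinstein \cite[Theorem 5.2.1]{SW}, $G_j$ is the generic fiber of the $p$-divisible group over $\cO_{C_x}$ with Tate module $\mf{k}_j$ and Hodge--Tate filtration $\mf{a}_x$. Its identity component $G_j^\circ$ is an open unit polydisc with a formal group law over $\cO_{C_x}$, and its other components are translates of $G_j^\circ$. Since $\mf{a}_x\cap\mf{g}=0$, the $p$-divisible group has no multiplicative part. If $\mf{a}_x$ lies in no rational hyperplane, it has no \'etale quotient, and then $G_j=G_j^\circ$.

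The inclusions of lattices induce isogenies $G_{j+1}\to G_j$ of degree $p$. The map $t\mapsto\exp(L(x)t)$ identifies $\B_{C_x}$ with an open subgroup of $G_0$, and the fiber $\mc{E}^{(j)}_x$ is the preimage of this subgroup in $G_j$. Division by $p^m$ on lattices identifies $G_{j+mh}$ with $G_j$. Under this identification $\mc{E}_x^{(j+mh)}=[p^m]^{-1}\mc{E}_x^{(j)}$, and these open subgroups exhaust $G_j$ as $m$ grows.

Let $\sigma_j$ generate the kernel of $G_{j+1}\to G_j$. If $\sigma_j\in G_{j+1}^\circ$, let $p^{-\beta_j}$ be the largest absolute value of its coordinates, so that $\beta_j>0$. Otherwise put $\beta_j=0$. The real number $\beta_j$ depends only on $j$ modulo $h$. By Tate--Oort \cite{TO}, the closure of $\langle\sigma_j\rangle$ in the $p$-divisible group has an equation $w^p=aw$ with $|a|\ge|p|$, and equality holds only for $\mu_p$. Here $|a|=p^{-(p-1)\beta_j}$. As there is no multiplicative part,
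\begin{equation}\label{eq.beta}
0\le\beta_j<\tfrac{1}{p-1}.
\end{equation}
If $\kappa_x$ is irrational, then every $\beta_j$ is positive.

\begin{lemma}\label{lem.estimates}
Let $\eps>0$. After shrinking $\tilde{U}$, the following hold for all large $j$, where $\sigma$ generates the deck group of $U^{(j+1)}\to U^{(j)}$.
\begin{enumerate}
\item[(a)] $\|\sigma f-f\|\le p^{-\beta_j+\eps}\|f\|$ for all $f\in\cO(U^{(j+1)})$.
\item[(b)] There is a $g\in\cO(U^{(j+1)})$ with $\sum_i\sigma^ig=1$ and $\|g\|\le p^{(p-1)\beta_j+\eps}$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat one residue class modulo $h$ at a time. So fix $0\le i<h$, write $\beta=\beta_i$, and consider $j=(n+m)h+i$, with $m$ large but fixed and $n\to\infty$. Put $\mc{E}'=\mc{E}^{(mh+i+1)}$, so that $\phi_n^*U^{(j+1)}=\mc{E}'$. On $\mc{E}'_x\subseteq G_{i+1}$ we may take $\sigma$ to be translation by $\sigma_i$.

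(a) We may assume $\beta>0$. Choose $s_0\in\cO_C$ with $p^{-\beta}<|s_0|\le p^{-\beta+\eps}$. In coordinates on $G_{i+1}^\circ$, the map $s\mapsto(s/s_0)\sigma_i$ is defined on the closed unit disc, and it sends $0$ to the origin and $s_0$ to $\sigma_i$. For large $m$ it factors through $\mc{E}_x'$, and its projection to $\B$ has the form $s(s-s_0)\psi(s)$ with $\|\psi\|<1$.

A sufficiently small change of $\psi$ changes neither the pullback of the Kummer cover $\mc{E}'_x$ to the disc nor its trivializations at $0$ and $s_0$. So we may assume that $\psi$ is a polynomial defined on an \'etale neighborhood of $x$, and then spread out the lift of the disc to $\mc{E}'$. \'Etale maps are open. Hence, after shrinking, for every geometric point $y$ of $\tilde{U}$ there is a disc in $\mc{E}'_y$ that passes through the origin at $s=0$ and through its $\sigma$-translate at $s=s_0$. For large $n$, map this disc to $U^{(j+1)}$. On it $f$ is a power series bounded by $\|f\|$, so $|f(\sigma y)-f(y)|\le|s_0|\,\|f\|$.

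(b) We first find a function $g_x$ on $G_{i+1}$ of trace $1$ and norm at most $p^{(p-1)\beta}$. If $\beta=0$, then $\sigma$ permutes the components freely, and we take the indicator function of a set of orbit representatives. If $\beta>0$, let $w$ be a coordinate on $G_{i+1}^\circ$ with $|w(\sigma_i)|=p^{-\beta}$. The formal group law shows that $|\sigma^kw-w|=p^{-\beta}$ everywhere on $G^\circ_{i+1}$ for $0<k<p$. By Lagrange interpolation,
\[ g_x=w^{p-1}\Big/\prod_{0<k<p}(w-\sigma^kw) \]
has trace $1$. We extend it to the other components by translation.

Restrict $g_x$ to $\mc{E}'_x$, and approximate it by a function defined over a finite extension $k'$ of the completed residue field $k(x)$. By part (1) the field $k(x)$ is perfectoid, so $k'/k(x)$ is $\eps'$-split for every $\eps'>0$. Apply the splitting, and approximate the result by a function $g'$ defined on $\mc{E}'$ over a neighborhood of $x$. We can arrange that $|g'|\le p^{(p-1)\beta+\eps/2}$ and $|\tr g'-1|\le|p|$ on a quasi-compact open subset containing the fiber over $x$. After shrinking, these inequalities hold on all of $\mc{E}'$. Dividing by the trace, we may assume $\tr g'=1$.

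We may assume that $m$ was chosen so that Proposition~\ref{prop.average} holds with a constant less than $\eps/2$. For large $n$, base change gives a $\sigma$-equivariant splitting $E$ of $\mc{E}'\times_{\tilde{U}}S\to U^{(j+1)}$. Take $g=E(g')$.
\end{proof}

\begin{lemma}\label{lem.monogenic}
Let $A'/A$ be a $\mathbb{Z}/p$-Galois extension of reduced affinoid $C$-algebras. Suppose it satisfies (a) and (b) of Lemma~\ref{lem.estimates} for some $\beta\ge0$ and some rational $\eps>0$ with $(p-1)\beta+\eps<1$. Put $\eta=p^3\eps$. Then there is a $z\in A'^\circ$, with characteristic polynomial $P$, such that
\[ p^\eta A'^\circ\subseteq A^\circ[z]\cong A^\circ[Z]/(P). \]
The coefficients of $Z,\dots,Z^{p-1}$ in $P$ have norm at most $p^{-\beta}$. If $\beta=0$, the discriminant of $P$ divides $p^\eta$.
\end{lemma}
\begin{proof}
Choose $c\in C$ with $p^{-\beta-p\eps}\le|c|\le p^{-\beta-(p-1)\eps}$, and put $z=c(\sigma-1)^{p-2}g$. By (a) and (b), $\|z\|\le1$. We have $(\sigma-1)^{p-1}\equiv\sum_i\sigma^i$ modulo $p\mathbb{Z}[\sigma]$, and $\|pg\|<1$. Hence $\|(\sigma z-z)/c-1\|<1$. It follows that the difference of any two distinct conjugates of $z$ is $c$ times a unit of $A'^\circ$. So the discriminant of $P=\prod_i(Z-\sigma^iz)$ is $c^{p(p-1)}$ times a unit, and $A'=A[Z]/(P)$. Also $P\equiv(Z-z)^p \bmod c$, which gives the bound on the coefficients.

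Let $f\in A'^\circ$, and write $f=F(z)$ with $F\in A[Z]$ of degree less than $p$. Then $F(\sigma^iz)=\sigma^if$ for all $i$. Newton's interpolation formula gives
\[ F=\sum_{k=0}^{p-1}f_k\prod_{i<k}(Z-\sigma^iz),\qquad f_0=f,\quad f_k=\frac{(\sigma-1)f_{k-1}}{\sigma^kz-z}. \]
By (a), $\|f_k\|\le p^{k(p+1)\eps}\le p^\eta$. So $p^\eta F\in A^\circ[Z]$.
\end{proof}

\subsection{Conclusion}
Let $m_0$ be as in Lemma~\ref{lem.frobenius}, and put $e=(m_0+2)h$. Choose a rational $0<\delta\le1/4$ that is at most every non-zero $\beta_j$. Neither $e$ nor $\delta$ is affected by shrinking. By \eqref{eq.beta}, we can choose a rational $\eps>0$ such that $(p-1)\beta_j+\eps<1$ for all $j$ and such that $\eta=p^3\eps$ satisfies $12p^e\eta\le\delta$.

Shrink $\tilde{U}$ as in Lemma~\ref{lem.estimates}. By Lemmas~\ref{lem.frobenius} and~\ref{lem.monogenic}, the algebras $\cO(U^{(j)})$ for large $j$ form a $(\delta,\eta,e)$-tower. Its $j$th step is radicial if $\beta_j>0$ and \'etale if $\beta_j=0$. By Proposition~\ref{prop.tilt}, $\tilde{U}^\flat$ is a pro-finite \'etale cover of $Y^\perf$ for a smooth affinoid $Y/C^\flat$ of pure dimension $d$. If $\kappa_x$ is irrational, every step is radicial, and so $\tilde{U}^\flat\cong Y^\perf$.

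Finally, replace $Y$ by an affinoid neighborhood of the image of $x$ that is standard \'etale over the $d$-dimensional torus over $C^\flat$. The perfection of that torus is the tilt of $\T^d_\infty$, and tilting preserves rational subsets and finite \'etale covers \cite{Scholze-Perfectoid}. This proves parts (2) and (3) of Theorem~\ref{thm.main}. \qed

\end{document}
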